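\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\S{\mathbb S}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}\def\de{{\rm d}}
\def\sT{{\sf T}}\def\sM{{\sf M}}\def\sP{{\sf P}}\def\sS{{\sf S}}
\def\sV{{\sf V}}\def\sF{{\sf F}}\def\sG{{\sf G}}\def\normal{{\sf N}}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cZ{\mathcal Z}
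\def\bu{{\boldsymbol u}}\def\bF{{\boldsymbol F}}\def\bphi{{\boldsymbol\varphi}}
\def\Err{{\rm Err}}\def\op{{\rm op}}\def\sign{{\rm sign}}\def\one{{\bf 1}}
\def\pto{\stackrel{p}{\to}}

\title{The generalization error of max-margin two-layer networks:\\
Feature learning and exact asymptotics in the proportional regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The margin and test error of max-margin classifiers are known exactly in high
dimension when the features are fixed in advance. We determine them when the
features are learned. The classifier is a two-layer ReLU network of unrestricted
width, with both layers optimized. The $n$ inputs are isotropic Gaussian vectors
in $\R^d$, or scale mixtures of these, and the labels depend in an arbitrary way
on a fixed number of projections.

For $d/n\to\psi$, we prove that the set of pairs (training outputs, prediction
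function) realized by networks of unit norm converges to a deterministic convex
set, described by a scalar Parisi functional. From this we derive: $(i)$~the limit
of the maximum margin; $(ii)$~the limiting law of the test score of a canonical
network with asymptotically maximal margin; $(iii)$~for noisy labels and scale
mixtures such as Student's $t$, the same law for the exact optimizer. In the last
case all networks with asymptotically maximal margin have the same limiting test
error, provided this law has no atom at zero.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A neural network can make its training set linearly separable in two ways. It can
send the inputs through a fixed map into a space of large dimension, or it can
learn the map from the data. Montanari, Ruan, Sohn and Yan \cite{MRSY} drew this
distinction, and computed the limiting margin and test error for the first
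mechanism. The present paper treats the second.

Let $\sigma(x)=\max(x,0)$, and consider the two-layer networks of unit norm,
\begin{equation}
\cB_d=\Big\{f(x)=\int_{\S^{d-1}}\sigma(w\cdot x)\,\mu(\de w):\ \|\mu\|_{\rm TV}\le1\Big\}.
\end{equation}
This is the closure of the set of networks $\sum_j a_j\sigma(w_j\cdot x)$, of any
width, with $\frac12\sum_j(a_j^2+\|w_j\|^2)\le1$. Networks that maximize the margin
over $\cB_d$ arise from logistic loss minimization with vanishing weight decay
\cite{WLLM}. Under convergence assumptions, they also arise from gradient flow on
wide networks \cite{CB}. For some distributions they learn from $O(d)$ samples,
while the neural tangent kernel needs order $d^2$ \cite{WLLM}.

In the regime $n\asymp d$ their test error has been controlled only through margin
bounds, which are not sharp even for linear classifiers \cite{MRSY}. The method of
\cite{MRSY} does not apply, because the constraints are no longer linear in a
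Gaussian matrix. The dual problem shows the difficulty. It requires minimizing
$\max_w|\sum_i\lambda_iy_i\sigma(w\cdot x_i)|$ over sample weights $\lambda$. The
inner maximum is the ground state energy of a spin glass, and $\lambda$ is chosen
after the disorder has been seen. Moreover, the optimal value alone does not
identify the test error.

\subsection{Overview of results}

We observe i.i.d.\ pairs $(y_i,\rho_ix_i)$, $i\le n$, where $n,d\to\infty$ and
$d/n\to\psi\in(0,\infty)$.

\begin{assumption}\label{as:1}
The vector $x_i\sim\gamma_d:=\normal(0,I_d)$ and the scale $\rho_i>0$ are
independent, and $\E\rho_i^{-2}<\infty$. The label $y_i\in\{\pm1\}$ satisfies
$\P(y_i=1\mid\rho_i,x_i)={\sf p}(\rho_iU^\sT x_i)$, where $U\in\R^{d\times k}$ has
orthonormal columns. The integer $k\ge1$, the measurable function
${\sf p}:\R^k\to[0,1]$ and the law of $\rho_i$ do not depend on $n$.
\end{assumption}

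Gaussian inputs correspond to $\rho_i=1$. One part of the main theorem uses a second
condition. It holds, for example, for multivariate Student inputs with any number
of degrees of freedom and a logistic link.

\begin{assumption}\label{as:2}
The law of $\rho_i$ has no atoms and has full support in $(0,\infty)$, and
$0<{\sf p}<1$.
\end{assumption}

With $(y,\rho,x)$ a fresh sample, define the margin, its maximum, and the test error:
\begin{equation}
\kappa(f)=\min_{i\le n}y_if(\rho_ix_i),\qquad \kappa_n=\max_{f\in\cB_d}\kappa(f),
\qquad \Err(f)=\P\big(yf(\rho x)\le0\big).
\end{equation}
The set $\cB_d$ is convex and compact in $L^2(\gamma_d)$. For $\eps\ge0$, let
$\hat f_{n,\eps}$ be the element of least $L^2(\gamma_d)$ norm in
$\{f\in\cB_d:\kappa(f)\ge\kappa_n-\eps\}$. Thus $\hat f_{n,0}$ is an exact
max-margin network. We prove the following.

\begin{description}
\item[The maximum margin.] We have $\kappa_n\pto\kappa^*$, where $\kappa^*$ is the
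value of a deterministic convex program.

\item[The prediction error.] If $\eps_n\to0$ slowly, the test score
$\hat f_{n,\eps_n}(x)$ converges in law to a variable $F^*$ given by the same
program. Under Assumption~\ref{as:2} one can take $\eps_n=0$. Every network of
margin $\kappa_n-o(1)$ then has limiting test error $\P(YF^*\le0)$, where $Y$ is
the label, provided $\P(F^*=0)=0$.

\item[The learned features.] The optimum is asymptotically attained by bundles of
neurons. The weights in a bundle share a component, computed by a bounded number
of multiplications by the data matrix and its transpose. Their remaining components
are mutually orthogonal. These help to fit the training set, but on test points
they only smooth the activation.

\item[Technical innovation.] We find the limit of the whole class $\cB_d$
(Theorem~\ref{thm:limit}). Although the width is unbounded, a scalar order parameter
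suffices. Once the shared component is removed, a neuron has many orthogonal
near-ground states. Averages over these states concentrate well enough to
withstand the adversarial choice of $\lambda$.
\end{description}

Some questions remain open. For $\rho_i=1$ we do not prove that the last statement
about all near-optimal networks holds, nor that one can take $\eps_n=0$. We also do
not exclude an atom of $F^*$ at zero. The limiting program is infinite-dimensional,
and we do not evaluate it numerically. Finally, our results concern global optima,
and not the time needed to find them.

\section{Further related work}

\paragraph{Fixed features.} Gardner \cite{Gardner} computed the maximum margin of a
linear classifier with random labels. General covariances and informative labels
were treated in \cite{MRSY}, and the $\ell_1$ margin in \cite{LS}. For extensions to
nonlinear random features, see \cite{MRSS,WHLFM}.

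\paragraph{Trained features.} Generalization bounds for $\cB_d$ appear in
\cite{Bach,WLLM,CB}. Sharp asymptotics are known after one gradient step \cite{Ba},
and for quadratic activations \cite{ETZK}, where the network is linear in $xx^\sT$.
Montanari and Urbani \cite{MU} study the training of wide networks by non-rigorous
dynamical mean field theory. Montanari and Zhou \cite{MZ24,MZ26} consider a fixed
number of neurons, and characterize what a class of iterative algorithms achieves.
We are not aware of a published exact result for max-margin ReLU networks with
$n\asymp d$.

\paragraph{Spin glasses.} A single neuron is a non-convex spherical perceptron. Its
free energy was predicted by the replica method \cite{FP,MZ24}, and was recently
established for a fixed bounded potential \cite{OAI}; see also \cite{CM}. We need
random unbounded potentials and a by-product of the cavity argument, so we include
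a proof. We claim no novelty for that formula. The proof uses Mourrat's contact
point method \cite{Mourrat}, the scheme of Aizenman, Sims and Starr \cite{ASS}, and
Panchenko's ultrametricity theorem \cite{Pan}. The idea that many orthogonal replicas
give uniform concentration is due to Subag \cite{Subag}. Our functional $\sM_0$ is
an analogue of the generalized TAP correction of \cite{Subag,CPS}.

\section{Main results}

Put $t_i=1/\rho_i$ and $z_i=U^\sT x_i$, and let $X\in\R^{n\times d}$ have rows $x_i$.
By homogeneity, $\kappa(f)\ge\kappa$ means that $y_if(x_i)\ge\kappa t_i$ for all $i$.
On $\R^n$ we use $\<u,v\>_n=u\cdot v/n$ and the associated norm $\|\cdot\|_n$.

\subsection{Introducing the asymptotic predictions}

Let $(Y,T,Z)$ be distributed as $(y_1,t_1,z_1)$, and let $G_0,G_1,\dots$ be
independent standard Gaussians, independent of $(Y,T,Z)$. Let $\cL$ be the space of
square integrable functions of $(Y,T,Z,G_1,G_2,\dots)$. Let $\tilde\cL$ be the
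subspace of functions of $(Z,G_1,G_2,\dots)$. Denote by $\cD_j$ the bounded Lipschitz
functions of $(Y,T,Z,G_1,\dots,G_j)$, and set $\cD=\bigcup_j\cD_j$.

Fix an orthonormal basis $(e_j)_{j\ge1}$ of $\cL$ with $e_j\in\cD_{j-1}$. To build
one, take a sequence in $\cD$ that contains an $L^2$-dense subset of each $\cD_j$.
At step $j$, orthonormalize its first member that lies in $\cD_{j-1}$ and outside
the span of $e_1,\dots,e_{j-1}$. For
$\theta=(\theta_0,\theta_1,\dots)\in\R^k\times\ell_2$ with $\|\theta\|\le1$, define
\begin{equation}
\tilde h_\theta=\theta_0\cdot Z+\sum_{j\ge1}\theta_jG_j,\qquad
h_\theta=\tilde h_\theta+\sqrt\psi\sum_{j\ge1}\theta_je_j,\qquad
s_\theta=\sqrt{1-\|\theta\|^2}.
\end{equation}
Here $\theta$ stands for the shared component of a bundle of neurons. Its
preactivation is $h_\theta$ on a training point and $\tilde h_\theta$ on a test point.

We next describe the orthogonal components. For a distribution function $\zeta$ on
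$[0,1]$, put $\chi_\zeta(q)=\int_q^1\zeta$. For a Lipschitz function $\phi$, let
$\sV_\phi(\zeta)=\Psi(0,0)$, where $\Psi$ solves the Parisi equation
\begin{equation}\label{eq:PDE}
\partial_q\Psi+\tfrac12\partial_x^2\Psi+\tfrac12\zeta(q)(\partial_x\Psi)^2=0,
\qquad\Psi(1,x)=\phi(x).
\end{equation}
If $\phi$ is random and takes finitely many values, define
\begin{equation}
\sP(\phi)=\inf_\zeta\big\{\E\,\sV_\phi(\zeta)+\psi\,\sS(\zeta)\big\},\qquad
\sS(\zeta)=\frac12\int_0^1\Big(\frac1{\chi_\zeta(q)}-\frac1{1-q}\Big)\de q.
\end{equation}
For $s\in[0,1]$ and $u,h,b\in\cL$ taking finitely many values, set
\begin{equation}\label{eq:M}
\sM(u,h,b,s)=\sup_{\beta>0}\frac1\beta\sP(\beta\phi),\qquad
\phi(x)=u\,\sigma(h+sx)+bx.
\end{equation}
The next proposition extends $\sM$ and relates it to the following quantity, defined
for $u,h,b\in\R^n$:
\begin{equation}
\Gamma_m(u,h,b,s;X)=\max_{w^1,\dots,w^m\ {\rm orthonormal}}\ \frac1m\sum_{a=1}^m
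\Big\{\<u,\sigma(h+sXw^a)\>_n+\<b,Xw^a\>_n\Big\}.
\end{equation}
It is proved in Appendix~\ref{app:neuron}.

\begin{proposition}\label{prop:neuron}
The function $\sM$ extends to $\cL^3\times[0,1]$, and
\begin{equation}
\sM_0(u,h,s):=\inf_{b\in\cL}\sM(u,h,b,s)
\end{equation}
is finite. Both are Lipschitz on bounded sets. Let $u_n,h_n,b_n\in\R^n$ be
deterministic, and suppose that their joint empirical distribution converges in
$W_2$ to the law of $(u,h,b)\in\cL^3$. Then:
\begin{enumerate}
\item[$(a)$] $\E\,\Gamma_1(u_n,h_n,b_n,s;X)\to\sM(u,h,b,s)$.
\item[$(b)$] For every $m$,
$\ \liminf_n\E\,\Gamma_m(u_n,h_n,0,s;X)\ge\sM_0(u,h,s)$.
\end{enumerate}
\end{proposition}

\begin{definition}\label{def:main}
For $\bu=(u,\tilde u)\in\cH:=\cL\oplus\tilde\cL$, let
$\Phi(\bu)=\max\{\Phi^+(\bu),\Phi^+(-\bu)\}$, where
\begin{equation}\label{eq:Phi}
\Phi^+(\bu)=\sup_{\|\theta\|\le1}\Big\{\sM_0(u,h_\theta,s_\theta)
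+\E\big[\tilde u\,\sigma(\tilde h_\theta+s_\theta G_0)\big]\Big\}.
\end{equation}
The \emph{asymptotic network class} and the \emph{asymptotic margin} are
\begin{align}
\cK&=\big\{(F,\tilde F)\in\cH:\ \E[uF]+\E[\tilde u\tilde F]\le\Phi(u,\tilde u)
\text{ for all }(u,\tilde u)\in\cH\big\},\\
\kappa^*&=\max\big\{\kappa:\ YF\ge\kappa T\text{ a.s., for some }(F,\tilde F)\in\cK\big\}.
\label{eq:primal}
\end{align}
The \emph{asymptotic test score} $F^*$ is the element $\tilde F$ of least norm among
the pairs that attain \eqref{eq:primal}.
\end{definition}

The set $\cK$ is closed and convex. It is bounded because $\Phi$ is bounded on the
unit ball, and it contains $0$ by Theorem~\ref{thm:limit} below. Hence the optimal
pairs form a nonempty, weakly compact convex set, and $F^*$ exists and is unique.

\subsection{Main statement}

\begin{theorem}\label{thm:main}
Let $d/n\to\psi\in(0,\infty)$, and let Assumption~\ref{as:1} hold.
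\begin{enumerate}
\item[$(a)$] We have $\kappa_n\pto\kappa^*\in(0,\infty)$. Moreover,
\begin{equation}\label{eq:dual}
\kappa^*=\min\big\{\Phi(Y\lambda,0):\ \lambda\in\cL,\ \lambda\ge0,\ \E[\lambda T]=1\big\}.
\end{equation}
\item[$(b)$] Let $\eps_n\to0$ sufficiently slowly. For a fresh sample, and
conditionally on the training data,
\begin{equation}\label{eq:score}
W_2\Big({\rm Law}\big(y,t,z,\hat f_{n,\eps_n}(x)\big),\ {\rm Law}(Y,T,Z,F^*)\Big)\pto0.
\end{equation}
In particular, $\Err(\hat f_{n,\eps_n})\pto\P(YF^*\le0)$ if $\P(F^*=0)=0$.
\item[$(c)$] Let Assumption~\ref{as:2} hold as well. Then \eqref{eq:score} holds for
every $\eps_n\to0$, including $\eps_n=0$. Further, all data-dependent $f_n\in\cB_d$
with $\kappa(f_n)-\kappa_n\pto0$ satisfy
\begin{equation}\label{eq:err}
\P(YF^*<0)-o_\P(1)\ \le\ \Err(f_n)\ \le\ \P(YF^*\le0)+o_\P(1).
\end{equation}
\end{enumerate}
\end{theorem}

It follows that $\kappa^*$ and the law of $(Y,T,Z,F^*)$ do not depend on the
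basis $(e_j)$.

\begin{remark}
The description of $\cK$ uses only that $\sigma$ is Lipschitz. For $\sigma(x)=x$ we
have $\sM=\E[uh]+\sqrt\psi\,\|su+b\|$, so $\sM_0=\E[uh]$ and
$\cK=\{(h_\theta,\tilde h_\theta)\}$. Take $k=1$ and $T=1$, and let $c$ be the norm of
$(\theta_j)_{j\ge1}$. The constraint $Yh_\theta\ge\kappa$ then implies
$\|(\kappa-\theta_0YZ-cG_0)_+\|\le\sqrt\psi\,c$. This is the inequality that
determines the isotropic margin in \cite{MRSY}.
\end{remark}

\subsection{Proof technique}

\noindent{\bf Parts $(a)$, $(b)$.} We compute the limit of the support function of
$\cB_d$. For the upper bound, we reveal $X$ along a growing number of adaptively
chosen directions. The unrevealed part of a neuron produces preactivations that are
orthogonal to all revealed functions of the samples. This accounts for the
multiplier $b$ in $\sM_0$. For the lower bound, Proposition~\ref{prop:neuron}$(b)$
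provides $m$ orthogonal vectors that attain $\sM_0$. Their average has deviations of
probability $e^{-cmn}$, which allows a union bound over all dual vectors.

\medskip\noindent{\bf Part $(c)$.} An optimal dual variable confines the neurons of
all near-optimal networks to a set of small Gaussian width. Given the support
vectors of $\hat f_{n,0}$, the other samples are i.i.d., and uniform convergence
holds on them. So a fresh constraint satisfied by $\hat f_{n,0}$ is nearly satisfied
by every near-optimal network. Under Assumption~\ref{as:2}, such constraints probe
every level of the score.

\section{Proofs}

We prove Theorem~\ref{thm:main} in five steps. The auxiliary results are proved in
the appendices.

\paragraph{Step 1: Coordinates adapted to the data.}
We may assume that $(y_i,t_i,z_i)_{i\ge1}$ is a single i.i.d.\ sequence. We construct
$v_j\in\R^d$ and $g_j\in\R^n$ recursively. Given the first $j-1$ of them and
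$\varphi\in\cD_{j-1}$, let $[\varphi]_n\in\R^n$ have entries
$\varphi(y_i,t_i,z_i,g_{1,i},\dots,g_{j-1,i})$. With $U_j=[U,v_1,\dots,v_j]$ and
$\Pi_j=I-U_jU_j^\sT$, set
\begin{equation}
v_j=\frac{\Pi_{j-1}X^\sT[e_j]_n}{\|\Pi_{j-1}X^\sT[e_j]_n\|},\qquad
g_j=Xv_j-\sqrt\psi\,[e_j]_n.
\end{equation}
If the denominator vanishes, let $v_j$ be a unit vector in the range of $\Pi_{j-1}$,
chosen as a function of $U_{j-1}$. Let $Q_j$ be the projector orthogonal to
$[e_1]_n,\dots,[e_j]_n$, and let $\cF_j$ be generated by $y,t,U_j,XU_j$. The next
lemma is proved in Appendix~\ref{app:cond}.

\begin{lemma}\label{lem:cond}
Fix $J$. Almost surely, the empirical distribution of
$(y_i,t_i,z_i,g_{1,i},\dots,g_{J,i})_{i\le n}$ converges in $W_2$ to the law of
$(Y,T,Z,G_1,\dots,G_J)$. Given $\cF_J$, the matrix $X\Pi_J$ is distributed as
$Q_JW\Pi_J$, where $W$ is an independent standard Gaussian matrix.
\end{lemma}

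Let $\cH_n=(\R^n,\|\cdot\|_n)\oplus L^2(\gamma_d)$. For
$\bphi=(\varphi,\tilde\varphi)\in\cD_J^2$, with $\tilde\varphi$ a function of
$(Z,G_1,\dots,G_J)$ only, set
$[\bphi]_n=([\varphi]_n,\tilde\varphi(U_J^\sT\,\cdot\,))\in\cH_n$. These $\bphi$ are
dense in $\cH$, and Lemma~\ref{lem:cond} gives
$\<[\bphi]_n,[\bphi']_n\>\to\<\bphi,\bphi'\>$.

We say that $\bu_n\in\cH_n$ converges \emph{weakly} to $\bu\in\cH$ if it is bounded
and $\<\bu_n,[\bphi]_n\>\to\<\bu,\bphi\>$ for all $\bphi$. It converges
\emph{strongly} if also $\|\bu_n\|\to\|\bu\|$. We use the same terms for each
component. The following facts are proved as in a fixed Hilbert space \cite{KS}.
Bounded sequences have weakly convergent subsequences. Every element of $\cH$ is a
strong limit. Norms are weakly lower semicontinuous. The scalar product of a weakly
and a strongly convergent sequence converges. By Lemma~\ref{lem:cond}, $t\to T$ and
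$XU_J\theta\to h_\theta$ strongly, for $\theta\in\R^{k+J}$.

Write $f(X)=(f(x_i))_{i\le n}$. The set $\cK_n=\{(f(X),f):f\in\cB_d\}\subset\cH_n$ has
support function $\Phi_n(\bu)=\max\{\Phi_n^+(\bu),\Phi_n^+(-\bu)\}$, where
\begin{equation}\label{eq:Phin}
\Phi_n^+(u,\tilde u)=\max_{w\in\S^{d-1}}\Big\{\<u,\sigma(Xw)\>_n
+\int\tilde u(x)\sigma(w\cdot x)\,\gamma_d(\de x)\Big\}.
\end{equation}
Since $\|X\|_\op\le C\sqrt n$ eventually, the $\cK_n$ are uniformly bounded and the
$\Phi_n$ are uniformly Lipschitz.

\begin{theorem}\label{thm:limit}
Under Assumption~\ref{as:1}, almost surely, the following hold along every
subsequence.
\begin{enumerate}
\item[$(a)$] If $\bu_n\to\bu$ strongly, then $\limsup\Phi_n(\bu_n)\le\Phi(\bu)$.
\item[$(b)$] If $\bu_n\to\bu$ weakly, then $\liminf\Phi_n(\bu_n)\ge\Phi(\bu)$.
\item[$(c)$] Weak limits of points of $\cK_n$ lie in $\cK$. Every point of $\cK$ is a
strong limit of points of $\cK_n$.
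\end{enumerate}
\end{theorem}

The first half of $(c)$ follows from $(a)$. For the second half, let
$\bF_n\to\bF\in\cK$ strongly, and suppose that ${\rm dist}(\bF_n,\cK_n)\ge\eps$ along a
subsequence. Then $\<\bu_n,\bF_n\>\ge\Phi_n(\bu_n)+\eps$ for some unit vectors $\bu_n$.
By $(b)$, a weak limit satisfies $\<\bu,\bF\>\ge\Phi(\bu)+\eps$, a contradiction. It
remains to prove $(a)$ and $(b)$, and it suffices to do so for $\Phi_n^+$ and $\Phi^+$.

\paragraph{Step 2: The upper bound.}
Fix $u\in\cD_J$, $b\in{\rm span}(e_1,\dots,e_J)$, and $\theta\in\R^{k+J}$ with
$\|\theta\|\le1$. We claim that, almost surely,
\begin{equation}\label{eq:ub}
\limsup_n\ \max_{w\in\S^{d-1},\ \Pi_Jw=w}
\big\<[u]_n,\sigma(XU_J\theta+s_\theta Xw)\big\>_n\le\sM(u,h_\theta,b,s_\theta).
\end{equation}
With $W$ an independent standard Gaussian matrix, set
\[
X^\sharp=X\Pi_J+(I-Q_J)W\Pi_J+W(I-\Pi_J).
\]
By Lemma~\ref{lem:cond}, $X^\sharp$ is standard Gaussian and independent of $\cF_J$.
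Let $w$ attain the maximum in \eqref{eq:ub}. Then $Xw=Q_JXw$, so
$\<[b]_n,Xw\>_n=0$. Also $w$ is independent of $W$, so $\|X^\sharp w-Xw\|^2$ is
chi-squared with at most $J$ degrees of freedom. The maximum is therefore at most
$\Gamma_1([u]_n,XU_J\theta,[b]_n,s_\theta;X^\sharp)+o(1)$. Gaussian concentration
given $\cF_J$ and Proposition~\ref{prop:neuron}$(a)$ yield \eqref{eq:ub}. By
separability and Lipschitz continuity, \eqref{eq:ub} holds for all $J,u,b,\theta$
simultaneously.

By continuity, it suffices to prove $(a)$ for $\bu_n=[\bu]_n$, with $\bu$ in the dense
class. Let $w_n$ attain \eqref{eq:Phin}, and pass to a subsequence that realizes the
$\limsup$. By a diagonal argument, we may assume that $U_J^\sT w_n\to\theta^J$ for
every $J$, where the $\theta^J$ are the truncations of some $\theta$ with
$\|\theta\|\le1$. Decompose $w_n=U_JU_J^\sT w_n+\Pi_Jw_n$. For $b$ in the span of the
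$e_j$ and all large $J$, Eq.~\eqref{eq:ub} gives
\[
\limsup_n\Phi_n^+(\bu_n)\le\sM(u,h_{\theta^J},b,s_{\theta^J})
+\E\big[\tilde u\,\sigma(\tilde h_{\theta^J}+s_{\theta^J}G_0)\big].
\]
Let $J\to\infty$ and then minimize over $b$. Since $(e_j)$ is a basis, the result is
at most $\Phi^+(\bu)$.

\paragraph{Step 3: The lower bound.}
By continuity, the supremum in \eqref{eq:Phi} can be restricted to a countable set of
finitely supported $\theta$. Fix such a $\theta\in\R^{k+J}$. Abbreviate $s=s_\theta$,
$\Gamma_m(u,h)=\Gamma_m(u,h,0,s;X)$, and let $\bar\Gamma_m(u,h)$ be its expectation
for deterministic $u,h\in\R^n$.

For orthonormal $w^a$ and any matrix $\Delta$, we have
$\sum_a\|\Delta w^a\|\le\sqrt m\,\|\Delta\|_F$. Hence $\Gamma_m(u,h)$ is a Lipschitz
function of $X$ with constant $\|u\|_n/\sqrt{mn}$. For $\|u\|_n\le B$ this gives
\[
\P\big(|\Gamma_m(u,h)-\bar\Gamma_m(u,h)|>\eps\big)\le2e^{-mn\eps^2/(2B^2)}.
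\]
The set $\{\|u\|_n,\|h\|_n\le B\}$ has an $\eps$-net of size $(3B/\eps)^{2n}$, and both
functions are $C_B$-Lipschitz on it. Thus, for all $m\ge m_0(B,\eps)$, almost surely,
\begin{equation}\label{eq:unif}
\limsup_n\sup_{\|u\|_n,\|h\|_n\le B}|\Gamma_m(u,h)-\bar\Gamma_m(u,h)|\le C_B\,\eps.
\end{equation}
We intersect these events over countably many $\theta,B,\eps,m$.

Now let $(u_n,\tilde u_n)\to(u,\tilde u)$ weakly, and put $h_n=XU_J\theta$. Choose a
finite partition of the probability space such that the conditional expectations
$\bar u,\bar h$ of $u,h_\theta$ are within $\eps$ of these variables in $\cL$. We can
take its cells to depend on finitely many coordinates, and to have positive
probability and null boundary. The partition then splits the samples into cells. Let
$\bar u_n,\bar h_n$ be the cell averages of $u_n,h_n$. The indicators of the cells
converge strongly, so the empirical distribution of $(\bar u_n,\bar h_n)$ converges in
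$W_2$ to the law of $(\bar u,\bar h)$. Also $\limsup\|h_n-\bar h_n\|_n\le\eps$.

The function $\bar\Gamma_m(\,\cdot\,,\bar h_n)$ is convex and invariant under
permutations within cells. Therefore
$\bar\Gamma_m(u_n,\bar h_n)\ge\bar\Gamma_m(\bar u_n,\bar h_n)$. Combining this with
\eqref{eq:unif} and Proposition~\ref{prop:neuron}$(b)$, we get
\begin{equation}\label{eq:lb}
\liminf_n\Gamma_m(u_n,h_n)\ge\sM_0(u,h_\theta,s)-C\eps.
\end{equation}

Let $w^1,\dots,w^m$ attain $\Gamma_m(u_n,h_n)$, and consider the bundle
\[
f(x)=\frac1m\sum_{a=1}^m\sigma\big((U_J\theta+sw^a)\cdot x\big).
\]
By Bessel's inequality, its weight vectors are at average distance at most
$2/\sqrt m$ from $\S^{d-1}$. Hence
$\Phi_n^+(u_n,\tilde u_n)\ge\Gamma_m(u_n,h_n)+\int\tilde u_nf\,\de\gamma_d-C/\sqrt m$.
Under $\gamma_d$, the variables $w^a\cdot x$ are i.i.d.\ standard Gaussian. The
difference $|f(x)-\E_{G_0}\sigma(U_J\theta\cdot x+sG_0)|$ is at most the $W_1$ distance
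between their empirical distribution and $\normal(0,1)$. Its $L^2$ norm thus vanishes
as $m\to\infty$, uniformly in $n$. So the limit points of
$\int\tilde u_nf\,\de\gamma_d$ are within $o_m(1)$ of
$\E[\tilde u\,\sigma(\tilde h_\theta+sG_0)]$. Use \eqref{eq:lb}, let $m\to\infty$ and
then $\eps\to0$, and maximize over $\theta$. This completes the proof of
Theorem~\ref{thm:limit}.

\paragraph{Step 4: The margin and the test score.}
The margin involves every sample, whereas Theorem~\ref{thm:limit} gives approximation
in mean square. The next lemma, proved in Appendix~\ref{app:coer}, bridges this gap.

\begin{lemma}\label{lem:coer}
There is $c>0$ such that, almost surely for large $n$, we have
$\Phi_n(y\odot\lambda,0)\ge c\|\lambda\|_n$ for all $\lambda\in\R^n_{\ge0}$.
Consequently, for each $v\in\R^n$ there is $f\in c^{-1}\|v\|_n\cB_d$ with
$y_if(x_i)\ge v_i$ for all $i$.
\end{lemma}

Taking $v=t$ shows that $\liminf\kappa_n>0$. Also $\kappa_n\le C/\|t\|_n$. Weak limits
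preserve nonnegativity, so Theorem~\ref{thm:limit}$(c)$ gives
$\limsup\kappa_n\le\kappa^*$. By the minimax theorem, there is $\lambda_n\ge0$ with
$\<\lambda_n,t\>_n=1$ and $\Phi_n(y\odot\lambda_n,0)=\kappa_n$. This sequence is bounded
by Lemma~\ref{lem:coer}. Let $\lambda^*$ be a weak limit along a subsequence realizing
$\liminf\kappa_n$. It is feasible in \eqref{eq:dual}, and
Theorem~\ref{thm:limit}$(b)$ gives $\Phi(Y\lambda^*,0)\le\liminf\kappa_n$. On the other
hand, each feasible $\lambda$ satisfies
$\Phi(Y\lambda,0)\ge\E[\lambda YF]\ge\kappa^*$, with $F$ optimal in \eqref{eq:primal}.
This proves part $(a)$.

Let $(F,F^*)$ be optimal, and choose $f_n\in\cB_d$ with $(f_n(X),f_n)\to(F,F^*)$
strongly. The violation $v=(\kappa^*t-y\odot f_n(X))_+$ satisfies $\|v\|_n\to0$. Add to
$f_n$ the network given by Lemma~\ref{lem:coer}, and divide by $1+c^{-1}\|v\|_n$. The
result lies in $\cB_d$, has margin $\kappa^*-o(1)$, and converges strongly to $F^*$.
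Hence $\limsup\|\hat f_{n,\eps}\|\le\|F^*\|$ for each fixed $\eps>0$. For $\eps_n\to0$
slowly enough, we get
\begin{equation}\label{eq:norm}
\|\hat f_{n,\eps_n}\|\le\|F^*\|+o_\P(1).
\end{equation}

We now show that \eqref{eq:norm} implies \eqref{eq:score}, for any $\eps_n\to0$. By
passing to subsequences, we may assume that \eqref{eq:norm} holds almost surely. Every
weak limit of $(\hat f_{n,\eps_n}(X),\hat f_{n,\eps_n})$ is an optimal pair whose second
component has norm at most $\|F^*\|$. That component equals $F^*$, and so
$\hat f_{n,\eps_n}\to F^*$ strongly. This means that
$\|\hat f_{n,\eps_n}-\tilde\varphi(U_J^\sT\,\cdot\,)\|\to\|F^*-\tilde\varphi\|$ for each
$\tilde\varphi$ in the dense class. For a fresh sample, $(y,t,U_J^\sT x)$ has exactly the
law of $(Y,T,Z,G_1,\dots,G_J)$. Part $(b)$ follows.

\paragraph{Step 5: Exact and approximate optimizers.}
The last ingredient is proved in Appendix~\ref{app:dom}.

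\begin{proposition}\label{prop:dom}
Let Assumptions~\ref{as:1} and~\ref{as:2} hold, and let $f_n\in\cB_d$ satisfy
$\kappa(f_n)-\kappa_n\pto0$. Then, for $a\in\{\pm1\}$ and $\eta>0$,
\[
\gamma_d\big\{x:\ a\hat f_{n,0}(x)>(af_n(x))_++\eta\big\}\pto0.
\]
\end{proposition}

Elements of $\cB_d$ have fourth moment at most $3$, so the proposition gives
$\|\hat f_{n,0}\|\le\|f_n\|+o_\P(1)$. Choosing for $f_n$ the network of part $(b)$, we
obtain \eqref{eq:norm} with $\eps_n=0$. Since $\|\hat f_{n,\eps}\|$ is nonincreasing in
$\eps$, Eqs.~\eqref{eq:norm} and \eqref{eq:score} hold for every $\eps_n\to0$.

For general $f_n$, the proposition shows that $f_n$ has the sign of $\hat f_{n,0}$ on
$\{|\hat f_{n,0}|>\eta\}$, outside a set of measure $o_\P(1)$. Hence
\[
\P(y\hat f_{n,0}(x)<-\eta)-o_\P(1)\le\Err(f_n)\le\P(y\hat f_{n,0}(x)\le\eta)+o_\P(1).
\]
Applying \eqref{eq:score} and letting $\eta\to0$ gives \eqref{eq:err}. The proof of
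Theorem~\ref{thm:main} is complete.

\appendix

\section{Notations}

We write $\|\cdot\|$ for Euclidean and $L^2$ norms, $\odot$ for the entrywise product,
and $W_1,W_2$ for Wasserstein distances. Scalar functions act on vectors entrywise.
Constants $c,C$ do not depend on $n$ and may change between occurrences. The Gaussian
width of $\cG\subset\S^{d-1}$ is ${\rm w}(\cG)=\E\sup_{w\in\cG}\xi\cdot w$, where the
expectation is over $\xi\sim\gamma_d$ only. In Appendix~\ref{app:neuron},
$\<\,\cdot\,\>$ is the average over independent replicas $w^1,w^2,\dots$ drawn from a
random measure on the sphere, and $R_{aa'}=w^a\cdot w^{a'}$. The uniform probability
measure on the sphere is $\de w$.

\section{Gaussian conditioning: Proof of Lemma~\ref{lem:cond}}\label{app:cond}

We use Bolthausen's conditioning technique \cite{Bolt} and induction on $j$. The claim
on the conditional law is clear for $j=0$. Suppose that it holds for $j-1$. Let
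$\hat e$ be the unit vector along $Q_{j-1}[e_j]_n$, or zero if this vector vanishes.
Given $\cF_{j-1}$, the vector $\Pi_{j-1}X^\sT\hat e$ determines $v_j$ and is independent
of $Q_jX\Pi_{j-1}$. Given this vector too, $Q_jXv_j$ and $Q_jX\Pi_j$ are independent
standard Gaussians on their ranges. Since $\hat e^\sT X\Pi_j=0$, we have
$Q_jX\Pi_j=X\Pi_j$. This proves the claim for $j$.

The same decomposition shows that, on an enlarged probability space,
\[
Xv_j=r_j\hat e+Q_j\xi_j.
\]
Here $r_j^2$ is chi-squared with $d-k-j+1$ degrees of freedom, and the
$\xi_j\sim\normal(0,I_n)$ are independent of each other and of $(y,t,XU)$. Suppose that
the empirical distributions converge at stage $j-1$. Then the empirical Gram matrix of
$[e_1]_n,\dots,[e_j]_n$ tends to the identity, so $\|\sqrt n\,\hat e-[e_j]_n\|_n\to0$.
By Borel--Cantelli, $r_j/\sqrt n\to\sqrt\psi$ and $\|(I-Q_j)\xi_j\|_n\to0$. Therefore
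$\|g_j-\xi_j\|_n\to0$ almost surely. The law of large numbers for
$(y,t,z,\xi_1,\dots,\xi_j)$ completes the induction.\qed

\section{Analysis of a single neuron: Proof of Proposition~\ref{prop:neuron}}
\label{app:neuron}

\subsection{Reduction to positive temperature}

Let $\phi$ be a random function with finitely many values, each smooth with bounded
derivatives of all positive orders. Let $\phi_i$ be i.i.d.\ copies, independent of $X$,
and put
\[
H(w)=\sum_{i\le n}\phi_i(x_i\cdot w),\qquad
\sF(n,d)=\E\log\int_{\S^{d-1}}e^{H(w)}\de w.
\]

\begin{proposition}\label{prop:parisi}
$(a)$ We have $\sF(n,d)/n\to\sP(\phi)$.

$(b)$ Suppose that $b=0$ minimizes $\sP(x\mapsto\phi(x)+bx)$ among real random variables
$b$ that are functions of $\phi$. Then, for every $m$,
\[
\liminf_n\ \E\max_{w^1,\dots,w^m\ {\rm orthonormal}}\ \frac1{mn}\sum_{a=1}^mH(w^a)\ge\sP(\phi).
\]
\end{proposition}

We first deduce Proposition~\ref{prop:neuron}. The function $\E\,\Gamma_m$ is invariant
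under permutations of the samples. It is Lipschitz in $b$, and Lipschitz in $(u,h,s)$ on
bounded sets, uniformly in $b$, $m$ and $n$. Hence it suffices to treat finitely valued
$(u,h,b)$, with the coordinates of $(u_n,h_n,b_n)$ sampled i.i.d. The extension of $\sM$
and the Lipschitz bounds then follow from $(a)$. We may also mollify $\sigma$, at an
arbitrarily small cost that is uniform in $b$ and $\beta$.

The quantity $(\beta n)^{-1}\E\log\int e^{\beta H}\de w$ increases with $\beta$. Since
$H/n$ is Lipschitz on the sphere with constant $C\|X\|_\op/\sqrt n$, this quantity is
within $O(\beta^{-1}\log\beta)$ of $\E\max H/n$. This proves
Proposition~\ref{prop:neuron}$(a)$.

Let $\phi$ be as in \eqref{eq:M}. Restricting the integral to a cap of angle $\pi/3$
around $X^\sT b_n$ gives $\beta^{-1}\sP(\beta\phi)\ge\frac12\sqrt\psi\,\|b\|-C$ for
$\beta\ge1$, with $C$ depending only on $\psi,\|u\|,\|h\|$. Thus $\sM_0$ is finite, and
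$\beta^{-1}\sP(\beta\phi)$ attains a minimum $p_\beta$ over the finite-dimensional space
of functions $b$ of $(u,h)$. Apply Proposition~\ref{prop:parisi}$(b)$ at a minimizer
$b$. The average of $m$ orthonormal vectors has norm $m^{-1/2}$, so
\[
\liminf_n\E\,\Gamma_m(u_n,h_n,0,s;X)\ge p_\beta-C\|b\|m^{-1/2}.
\]
Since $\Gamma_m$ is nonincreasing in $m$, the last term can be dropped. By monotonicity
in $\beta$ and coercivity in $b$, we have $\sup_\beta p_\beta=\min_b\sM\ge\sM_0$. This
proves Proposition~\ref{prop:neuron}$(b)$.

\subsection{Tools}

\paragraph{The Parisi equation.}
For a step function $\zeta$, Eq.~\eqref{eq:PDE} is solved by the Cole--Hopf
transformation. For step functions $\zeta,\zeta'$ with values in $[0,1]$,
\begin{equation}\label{eq:var}
\sV_\phi(\zeta')-\sV_\phi(\zeta)=\frac12\int_0^1(\zeta'-\zeta)(q)\,\gamma(q)\,\de q,
\end{equation}
where $\gamma$ is nondecreasing and $0\le\gamma\le\|\phi'\|_\infty^2$. To see this,
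differentiate \eqref{eq:PDE} along the segment between $\zeta$ and $\zeta'$. Then
$\gamma(q)$ is the average over the segment of $\E[\partial_x\Psi(q,X_q)^2]$, where
$\de X_q=\zeta\,\partial_x\Psi\,\de q+\de B_q$, $X_0=0$, and $B$ is a Brownian motion.
The process $\partial_x\Psi(q,X_q)$ is a bounded martingale. Consequently $\sV_\phi$
extends to an $L^1$-Lipschitz function of $\zeta$, and integration by parts gives
\begin{equation}\label{eq:mono}
\chi_\zeta\le\chi_{\zeta'}\quad\Longrightarrow\quad\sV_\phi(\zeta)\le\sV_\phi(\zeta').
\end{equation}
For general $\zeta$, the solution $\Psi$ is the limit of the step solutions, and its
spatial derivatives are bounded and continuous. These facts are standard; see
\cite{AC,JT}.

\paragraph{Ruelle cascades.}
Call $\zeta$ \emph{regular} if it equals $\zeta_\ell$ on $[q_{\ell-1},q_\ell)$ for
$\ell\le r$, and equals $1$ on $[q_r,1]$, where $0=q_0<\dots<q_r<1$ and
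$0<\zeta_1<\dots<\zeta_r<1$. Let $(v_\alpha)_{\alpha\in\mathbb N^r}$ be the Ruelle
cascade with parameters $(\zeta_\ell)$. Write $\alpha|\ell$ for the ancestor of $\alpha$
at depth $\ell$, and $\alpha\wedge\alpha'$ for the depth of the last common ancestor.
Attach i.i.d.\ marks $\xi$ to the vertices. Given a function $A_r$ of $r$ marks, define
$A_{\ell-1}=\zeta_\ell^{-1}\log\E_{\xi_\ell}e^{\zeta_\ell A_\ell}$, and assume that $A_0$
is finite. We use the following facts \cite[Chapters 2 and 4]{Pan}.
\begin{itemize}
\item The variable
$\log\sum_\alpha v_\alpha\exp A_r(\xi_{\alpha|1},\dots,\xi_{\alpha|r})$ has mean $A_0$.
Its deviation from $A_0$ is a difference of two variables, each distributed as the
logarithm of the total unnormalized mass of the cascade. So the deviation is bounded in
$L^1$ in terms of $(\zeta_\ell)$ alone.
\item Sample $\alpha^1,\alpha^2$ with weights proportional to $v_\alpha e^{A_r}$. After
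averaging over the cascade and the marks, $q_{\alpha^1\wedge\alpha^2}$ has distribution
function $\zeta$.
\end{itemize}

\paragraph{Ghirlanda--Guerra identities.}
A sequence of random measures on unit spheres satisfies (GG) if, for all $m\ge2$,
$p\ge1$ and all continuous functions $g$ of $(R_{aa'})_{a,a'\le m}$,
\[
m\,\E\<gR_{1,m+1}^p\>-\E\<g\>\,\E\<R_{12}^p\>-\sum_{a=2}^m\E\<gR_{1a}^p\>\to0.
\]
In this case, every limit of the off-diagonal overlap array is nonnegative. Its law is a
continuous function of the distribution function $\zeta$ of $R_{12}$. For regular $\zeta$
it is the law of $(q_{\alpha^a\wedge\alpha^{a'}})$ under the cascade
\cite[Chapter 2]{Pan}.

Let $\zeta^{(n)}$ be the distribution function of $(R_{12})_+$ under $\E\<\,\cdot\,\>$.
Let each of $\phi_1,\dots,\phi_M$ be Lipschitz or a concave quadratic, and let
$x_1,\dots,x_M$ be fresh Gaussian vectors. Then (GG) implies
\begin{equation}\label{eq:cavity}
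\E\log\Big\<\exp\sum_{i\le M}\phi_i(x_i\cdot w)\Big\>
-\sum_{i\le M}\sV_{\phi_i}(\zeta^{(n)})\to0.
\end{equation}
Indeed, replace the bracket by an average over $L$ replicas. The two differ by
$O(L^{-1/2})$ in $L^2$, and their logarithms are bounded in $L^2$ by Jensen's
inequality. So the error vanishes as $L\to\infty$, uniformly in the measure. The new
expression is the mean of a continuous function of the overlaps. The limit of the first
term in \eqref{eq:cavity} is therefore a continuous function of $\zeta$. For regular
$\zeta$ it is given by the cascade recursion, which is the Cole--Hopf solution of
\eqref{eq:PDE}.

\paragraph{The perturbation.}
For $\omega\in[0,3]^{\mathbb N}$ and independent standard Gaussian tensors $g^{(p)}$, let
\[
H^\omega(w)=\sum_{p\ge1}\omega_pH_p(w),\qquad
H_p(w)=d^{3/8}2^{-p}\,g^{(p)}\cdot w^{\otimes p}.
\]
Adding $H^\omega$ changes expected free energies by $O(d^{3/4})$, and
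$\E\sup|H^\omega|=O(d^{7/8})$. Adding one sample changes them by $O(1)$, by Jensen's
inequality. All systems below have $O(d)$ samples. Their partition functions satisfy
$\E|\log\cZ-\E\log\cZ|\le C\sqrt d$. This follows from the cascade bound above,
Gaussian concentration in $(x_i)$ and $(g^{(p)})$, and bounded differences in $(\phi_i)$.

Let $\eta=d^{-1/8}$. Let $c_+$ and $c_-$ be the forward and backward difference quotients
of $\E\log\cZ$ in $\omega_p$ with step $\eta$. Then $D_p=\eta(c_+-c_-)\ge0$ is the second
difference. We have $\eta\<(H_p-c_+)_+\>\le\log(1+\<e^{\eta(H_p-c_+)}\>)$, and
$\log\<e^{\eta(H_p-c_+)}\>$ is a difference of two centered free energies. The same
argument applies to $(c_--H_p)_+$. Hence
\[
\E\<|H_p-c_+|\>\le(D_p+C\sqrt d)/\eta.
\]
Suppose that $\omega\in[1,2]^{\mathbb N}$ and $D_p=O(d^{9/16})$ for all $p\le\log d$. Then
the right-hand side is $o(d^{3/4})$, and Gaussian integration by parts in $g^{(p)}$ gives
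(GG).

Finally, consider a convex function of $\omega$ with oscillation $O(d^{3/4})$. For $\omega$
uniform on $[1,2]^{\mathbb N}$, its second differences have mean
$O(\eta^2d^{3/4})=O(\sqrt d)$. So, with probability $1-o(1)$, they are at most $d^{9/16}$
for all $p\le\log d$. We call such $\omega$ \emph{good} for this function. By a
subsequence argument, the errors in \eqref{eq:cavity} below vanish uniformly over good
$\omega$ and over the systems considered.

\subsection{Upper bound on the free energy}

Approximating $\zeta$ from above decreases $\sS$, so the infimum in $\sP$ can be taken over
regular $\zeta$. Fix one, and let $\chi_\ell=\chi_\zeta(q_{\ell-1})$ for $\ell\le r+1$.
With $\bar q=q_{\alpha^1\wedge\alpha^2}$, set
\[
c_\ell=1-\E[\bar q\,\one_{\bar q\ge q_\ell}]=\zeta_\ell q_\ell+\chi_{\ell+1}.
\]
Using marks $\xi\sim\gamma_d$, define for $0\le j\le n$
\begin{align*}
\sF_j(\tau,\omega)&=\E\log\sum_\alpha v_\alpha\int\exp\Big(\sum_{i\le j}\phi_i(x_i\cdot w)
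+H^\omega(w)+\sqrt d\sum_{\ell\le r}\tau_\ell\,\xi_{\alpha|\ell}\cdot w\Big)\de w,\\
\sG_j(\omega)&=\sup_{\tau_1,\dots,\tau_r\ge d^{-1/8}}
\Big\{\sF_j(\tau,\omega)-\frac12\sum_{\ell\le r}(dc_\ell+2)\tau_\ell^2\Big\}.
\end{align*}
Taking $\tau_\ell=d^{-1/8}$ and using Jensen's inequality, we get
$\sF(n,d)\le\sG_n(\omega)+o(d)$.

\paragraph{The initial value.} We show that $\sG_0\le d\,\sS(\zeta)+o(d)$. For $B\ge1$ and
$\xi\in\R^d$, compare the sphere of radius $\sqrt d$ with $\normal(0,I_d/B)$ restricted to
its exterior. Stirling's formula gives
\[
\int e^{\sqrt d\,\xi\cdot w}\de w\le\frac{e^{\|\xi\|^2/(2B)}}{\gamma_d\{\|x\|^2\ge Bd\}}
\le CB\sqrt d\,\exp\Big(\frac{\|\xi\|^2}{2B}+\frac d2(B-1-\log B)\Big).
\]
Choose $B_1=1/\chi_1$, $B_{\ell+1}=B_\ell+\zeta_\ell\tau_\ell^2$ and $B=B_{r+1}$. Since
$\log B\le C+\sum_\ell\tau_\ell^2$, the cascade recursion gives, uniformly in $\tau$,
\[
\sF_0-\sum_\ell\tau_\ell^2\le\frac d2\,\Lambda+o(d),\qquad
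\Lambda:=B-1-\log B+\sum_{\ell\le r}\frac1{\zeta_\ell}\log\frac{B_{\ell+1}}{B_\ell}.
\]
Put $\nu_\ell=B_\ell\chi_\ell$. Direct integration and summation by parts yield
\[
2\,\sS(\zeta)=\log\chi_{r+1}+\sum_{\ell\le r}\frac1{\zeta_\ell}\log\frac{\chi_\ell}{\chi_{\ell+1}},
\qquad
\sum_{\ell\le r}c_\ell\tau_\ell^2=B-\nu_{r+1}+\sum_{\ell\le r}\frac{\nu_{\ell+1}-\nu_\ell}{\zeta_\ell}.
\]
Let $K_\ell=\nu_\ell-1-\log\nu_\ell\ge0$ and $\zeta_{r+1}=1$. Since $K_1=0$, we obtain the
claim from
\[
\Lambda-\sum_{\ell\le r}c_\ell\tau_\ell^2-2\,\sS(\zeta)
=K_{r+1}+\sum_{\ell\le r}\frac{K_\ell-K_{\ell+1}}{\zeta_\ell}
=\sum_{\ell=2}^{r+1}K_\ell\Big(\frac1{\zeta_\ell}-\frac1{\zeta_{\ell-1}}\Big)\le0.
\]

\paragraph{The increments.} We have $|\sG_j-\sG_{j-1}|\le C$, and $\sG_{j-1}$ is convex in
$\omega$ with oscillation $O(d^{3/4})$. Let $\omega$ be good for $\sG_{j-1}$. Let $\tau$
attain $\sG_j(\omega)$ within $1/d$, and let $\<\,\cdot\,\>$ be the Gibbs average
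corresponding to $\sF_{j-1}(\tau,\omega)$. Then
\begin{equation}\label{eq:incr}
\sG_j(\omega)-\sG_{j-1}(\omega)\le\E\log\<e^{\phi_j(x_j\cdot w)}\>+1/d.
\end{equation}
The point $\tau$ attains $\sG_{j-1}(\omega)$ within $O(1)$. Hence the second differences of
$\sF_{j-1}(\tau,\cdot)$ at $\omega$ exceed those of $\sG_{j-1}$ by at most $O(1)$, and (GG)
holds.

Next, increase $\tau_\ell$ by $d^{-1/2}$. Convexity of $\sF_{j-1}$ in $\tau_\ell$ and
near-optimality give
$\partial_{\tau_\ell}\sF_{j-1}\le(dc_\ell+2)\tau_\ell+O(\sqrt d)$. Integration by parts gives
$\partial_{\tau_\ell}\sF_{j-1}=d\tau_\ell(1-\E\<R_{12}\one_{\bar q\ge q_\ell}\>)$. Since
$\tau_\ell\ge d^{-1/8}$,
\[
\E\<R_{12}\one_{\bar q\ge q_\ell}\>\ge\E[\bar q\,\one_{\bar q\ge q_\ell}]-o(1).
\]
Recall that $\bar q$ has distribution function $\zeta$ under $\E\<\,\cdot\,\>$. For
$q\in[q_{\ell-1},q_\ell]$ it follows that
\[
\E\<(R_{12}-q)_+\>\ge\E\<(R_{12}-q)\one_{\bar q\ge q_\ell}\>\ge\E(\bar q-q)_+-o(1).
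\]
For $q\ge q_r$ this bound is trivial. Since $\E(\bar q-q)_+=1-q-\chi_\zeta(q)$, every
limiting overlap distribution $\zeta'$ satisfies $\chi_{\zeta'}\le\chi_\zeta$. By
\eqref{eq:cavity} and \eqref{eq:mono}, the right-hand side of \eqref{eq:incr} is at most
$\E\,\sV_\phi(\zeta)+o(1)$. Averaging over $\omega$ and summing over $j$, we conclude that
\[
\sF(n,d)\le n\,\E\,\sV_\phi(\zeta)+d\,\sS(\zeta)+o(d).
\]

\subsection{Lower bound on the free energy}

Fix an integer $M\ge1/\psi$. Use $Md$ samples, and replace each potential by zero with
probability $1-1/(M\psi)$. This changes the number of nonzero potentials by $o(d)$. Let
$\sF^\omega(j',j)$ be the perturbed free energy with $j'$ such samples in dimension $j$,
always with the factor $d^{3/8}$ in $H_p$. For $\sqrt d\le j\le d$, consider the system with
$j'=M(j-1)$ samples in dimension $j$. Let $\<\,\cdot\,\>$ be its Gibbs average and
$\zeta_{j,\omega}$ the distribution function of $(R_{12})_+$.

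Removing a dimension acts like adding a singular sample. For $\eps>0$, let
$e^{\phi^\eps(x)}=\sqrt{(1+\eps)/\eps}\;e^{-x^2/(2\eps)}$. We claim that
\begin{equation}\label{eq:slice}
\sF^\omega(j',j-1)-\sF^\omega(j',j)\le\E\log\<e^{\phi^\eps(x\cdot w)}\>+o(1).
\end{equation}
Take fresh $x,x'\sim\gamma_j$ and put $v=(x+\sqrt\eps\,x')/\sqrt{1+\eps}$. Let $\varrho(w)$ be
the Boltzmann weight, and let $A(v)$ be its average over the equator orthogonal to $v$. By
rotation invariance, $\E\log A(v)=\sF^\omega(j',j-1)$. As $\delta\to0$,
\[
\frac1{2\delta}\int\varrho(w)\one_{|v\cdot w|\le\delta}\,\de w\to\frac{a_jA(v)}{\|v\|},
\]
where $a_j\sim\sqrt{j/(2\pi)}$ is the density at zero of one coordinate of $w$. Averaging
over $x'$, Fatou's lemma gives
\[
\E_{x'}\frac{\sqrt{2\pi}\,a_jA(v)}{\|v\|}\le\int\varrho(w)e^{\phi^\eps(x\cdot w)}\de w.
\]
Since $\E\log(\sqrt{2\pi}\,a_j/\|v\|)\to0$, Jensen's inequality proves \eqref{eq:slice}.

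Solving \eqref{eq:PDE} with quadratic terminal data gives $\sV_{\phi^\eps}=-\sS_\eps$, where
\[
\sS_\eps(\zeta)=\frac12\int_0^1\Big(\frac1{\eps+\chi_\zeta(q)}-\frac1{\eps+1-q}\Big)\de q.
\]
Let $\cP_\eps=\psi^{-1}\E\,\sV_\phi+\sS_\eps$. Apply \eqref{eq:cavity} to \eqref{eq:slice},
and to the addition of $M$ samples. For $\omega$ good for $\sF^\omega(j',j)$, we get
\[
\sF^\omega(Mj,j)-\sF^\omega(M(j-1),j-1)\ge\cP_\eps(\zeta_{j,\omega})-o(1).
\]
For other $\omega$ the left-hand side is at least $-C_\eps$. Summing over $j$ gives
\begin{equation}\label{eq:ASS}
\sF(n,d)\ge\sum_{\sqrt d\le j\le d}\E_\omega\cP_\eps(\zeta_{j,\omega})-o(d).
\end{equation}
The $\cP_\eps$ are continuous on the compact set of distribution functions, and they
increase to $\cP_0$ as $\eps\downarrow0$. Hence $\min\cP_\eps\to\min\cP_0=\sP(\phi)/\psi$.
This proves Proposition~\ref{prop:parisi}$(a)$.

\subsection{Orthogonal near-ground states}

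The next lemma is an analogue of the fact that, without an external field, Parisi measures
have zero in their support \cite{AC}. Here the potential need not be even.

\begin{lemma}\label{lem:zero}
Under the hypothesis of Proposition~\ref{prop:parisi}$(b)$, every minimizer $\zeta$ of
$\cP_0$ satisfies $\zeta(q)>0$ for all $q>0$.
\end{lemma}

\begin{proof}
Suppose that the support of $\zeta$ starts at $q_*>0$. Since $\sS(\zeta)<\infty$, we have
$\chi:=\chi_\zeta(q_*)>0$. Let $g=\Psi(q_*,\cdot)$, which depends on $\phi$, and let
$G\sim\normal(0,q_*)$. Then $\sV_\phi(\zeta)=\E_Gg(G)$. We use three variations.

First, adding $bx$ to $\phi$ changes $\sV_\phi(\zeta)$ to $\E_Gg(G+b\chi)+b^2\chi/2$. Since
$(0,\zeta)$ minimizes jointly over $(b,\zeta)$, we have $\E_Gg'(G)=0$ for every value of
$\phi$.

Second, replace $\zeta$ by $\max(\zeta,\eta)$. This function is at least
$\zeta+\eta\one_{[0,q_*)}$, and differs from it by $o(\eta)$ in $L^1$. So $\sV_\phi$ becomes
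$\eta^{-1}\log\E_Ge^{\eta g(G)}+o(\eta)$, while $\sS$ decreases by at least
$\eta q_*^2/(4\chi^2)-o(\eta)$. Minimality gives
\[
\E\,{\rm Var}_G\,g(G)\ge\psi q_*^2/(2\chi^2).
\]

Third, set $\zeta$ to zero on $[q_*,q_*+\eta)$, and let $\delta=\int_{q_*}^{q_*+\eta}\zeta>0$.
By It\^o's formula, $\sV_\phi$ decreases by $\frac\delta2(\E_Gg'(G)^2+o(1))$. Meanwhile $\sS$
increases by $\frac\delta2(q_*/\chi^2+o(1))$. Minimality gives
\[
\E\,g'(G)^2\le\psi q_*/\chi^2.
\]

The Hermite expansion of $g$ has no linear term. Hence
${\rm Var}_G\,g(G)\le\frac{q_*}2\E_Gg'(G)^2$, with equality only if $g$ is a polynomial of
degree at most two. The two displays force equality for every value of $\phi$. As $g$ is
Lipschitz and has no linear term, it must be constant. This contradicts the first display.
\end{proof}

By part $(a)$, the left-hand side of \eqref{eq:ASS} is $d\min\cP_0+o(d)$. Each summand on
the right is at least $\min\cP_\eps$. Let $\eps=\eps_d\to0$ slowly. By Markov's inequality,
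there are $j=d-o(d)$ and good $\omega$ with
$\cP_{\eps_d}(\zeta_{j,\omega})\to\min\cP_0$. Every limit $\zeta$ of $\zeta_{j,\omega}$ then
minimizes $\cP_0$, so Lemma~\ref{lem:zero} applies to it.

In the limiting array, let $E_m$ be the event that $R_{aa'}\le\eta$ for all $a<a'\le m$. By
(GG), $\P(R_{a,m+1}>\eta\mid E_m)=(1-\zeta(\eta))/m$ for each $a\le m$. A union bound and
induction give $\P(E_m)\ge\zeta(\eta)^{m-1}>0$.

The Gibbs mass of $\{H+H^\omega<\log\cZ-\eta n\}$ is at most $e^{-\eta n}$. Also
$\log\cZ=n\sP(\phi)+o_\P(n)$ and $\sup|H^\omega|=o_\P(n)$. So, with probability bounded away
from zero, there are unit vectors $w^1,\dots,w^m$ with $|R_{aa'}|\le2\eta$ for $a\ne a'$ and
$H(w^a)\ge n(\sP(\phi)-2\eta)$. Orthonormalize them, embed them in $\R^d$, and correct the
number of samples. This costs $C_m\eta n+o(n)$. The maximum in
Proposition~\ref{prop:parisi}$(b)$ concentrates around its mean, so letting $\eta\to0$
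finishes the proof.\qed

\section{Coercivity of the dual problem: Proof of Lemma~\ref{lem:coer}}\label{app:coer}

All events below have exponentially small failure probability. We first construct
$f\in\cB_d$ with $y_if(x_i)\ge c$ for all $i$. We use small correlated perturbations of
random neurons, an idea related to the constructions in \cite{BELM}.

The vectors $\bar x_i=\Pi_0x_i/\|\Pi_0x_i\|$ are independent of the labels. Their Gram
matrix $K$ satisfies $\|K\|_\op\le C$. Let $\xi\sim\normal(0,\Pi_0)$. The signs
$s_i=\sign(\xi\cdot\bar x_i)$ have covariance $\Sigma_{ij}=\frac2\pi\arcsin K_{ij}$. This is
a convex combination of entrywise powers of $K$, so $\|\Sigma\|_\op\le\|K\|_\op$ by Schur's
inequality. Put $\Delta=\sum_jy_js_j\bar x_j$ and
\[
f_0(x)=\E_\xi\big[\,|(\xi+\eps\Delta)\cdot x|-|\xi\cdot x|\,\big].
\]
Then $\|\Delta\|\le C\sqrt d$, so $f_0\in C\sqrt d\,\cB_d$. Also
$\E_\xi(\Delta\cdot\bar x_i)^2\le\|\Sigma\|_\op\|K\|_\op^2\le C$. For real $a,D$, the
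difference $|a+\eps D|-|a|-\eps D\,\sign(a)$ is at most $2\eps|D|\one_{|a|\le\eps|D|}$ in
absolute value. For $a=\xi\cdot\bar x_i$ and $D=\Delta\cdot\bar x_i$, the last event has
probability $O(\eps^{2/3})$. By Cauchy--Schwarz,
\[
f_0(\bar x_i)=\eps y_i+\eps\sum_{j\ne i}y_jK_{ij}\Sigma_{ij}+O(\eps^{4/3}).
\]
Given $\bar x_i$ and the labels, the summands are independent, with subexponential norm
$O(1/d)$. By Bernstein's inequality, all $n$ sums are within $1/4$ of
$\beta=\E[K_{12}\Sigma_{12}]\sum_jy_j=O(1)$. Subtract
$\eps\beta\sqrt{\pi/2}\,\E_\xi|\xi\cdot x|$ from $f_0$. For a small constant $\eps$, the
result $f_1\in C\sqrt d\,\cB_d$ satisfies $y_if_1(\bar x_i)\ge\eps/2$. Since
$f_1(x_i)=\|\Pi_0x_i\|f_1(\bar x_i)$ and $\|\Pi_0x_i\|\ge\sqrt d/2$, rescaling gives the
desired $f$.

Let $u=y\odot\lambda$ with $\lambda\ge0$. The network $f$ shows that
$\Phi_n(u,0)\ge c\|u\|_1/n$. Since $\sigma(x)-\sigma(-x)=x$, we also have
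$\Phi_n(u,0)\ge\|X^\sT u\|/(2n)$. Following the usual argument for Kashin decompositions,
write $u=u'+u''$, where $u'$ holds the $\lceil\delta n\rceil$ entries of largest magnitude.
Then $\|u''\|_n\le\|u\|_1/(n\sqrt\delta)$. For a small constant $\delta$, the restricted
isometry property gives $\|X^\sT u'\|\ge\frac12\sqrt d\,\|u'\|$. With
$\|X\|_\op\le C\sqrt n$, this yields
\[
\|u\|_n\le C\big(\|X^\sT u\|+\|u\|_1\big)/n\le C\,\Phi_n(u,0).
\]
If the second assertion failed for some $v$, a separating hyperplane would give
$\lambda\ge0$ with $\<\lambda,v\>_n>c^{-1}\|v\|_n\Phi_n(y\odot\lambda,0)$. This contradicts
the first assertion.\qed

\section{Asymptotics of the prediction error: Proof of Proposition~\ref{prop:dom}}
\label{app:dom}

\subsection{Near-ground states have small Gaussian width}

\begin{lemma}\label{lem:width}
Let $u\in\cD$ satisfy $\P(u>c_0)>c_0>0$. Put $H(w;X)=\<[u]_n,\sigma(Xw)\>_n$ and, for
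$\delta>0$,
\[
\cG=\{w\in\S^{d-1}:\ H(w;X)\ge\max H(\,\cdot\,;X)-\delta\}.
\]
Then ${\rm w}(\cG)^2\le C\delta n$ with probability tending to one, where $C$ depends only on
$c_0$ and $\psi$.
\end{lemma}

\begin{proof}
Let $u\in\cD_J$ and $I=\{i:[u]_{n,i}>c_0\}$, so that $|I|\ge c_0n$ eventually. Suppose that
the event $\{{\rm w}(\cG)\ge\vartheta\sqrt n\}$ has probability bounded away from zero along a
subsequence, for some $\vartheta>0$. Then $\vartheta\le\sqrt\psi$. Let $\xi\sim\gamma_d$ be
independent, let $w$ maximize $\xi\cdot w$ over $\cG$, and put $a=Xw$. By Gaussian
concentration, $\xi\cdot\Pi_Jw={\rm w}(\cG)+O_\P(1)$. Since $\|a\|_n\le2+\sqrt\psi$, at least
$c_0n/2$ indices of $I$ satisfy $|a_i|\le L:=(2+\sqrt\psi)\sqrt{2/c_0}$.

Let $\eta=\vartheta^2/(4L^2)\le1$. Independently for $i\in I$, let $r_i=\pm1$ with probability
$\eta/2$ each. Set $r_i=0$ in all other cases. With $\hat r=Q_Jr/\|Q_Jr\|$, define
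\[
X^\flat=X+\hat r\,(\xi-X^\sT\hat r)^\sT\Pi_J.
\]
This resamples one row of $X\Pi_J$ in a rotated basis. By Lemma~\ref{lem:cond}, $X^\flat$ and
$X$ have the same law given $\cF_J$. Keeping $[u]_n$ fixed, conditional Gaussian concentration
gives $\max H(\,\cdot\,;X^\flat)=\max H(\,\cdot\,;X)+o_\P(1)$. Hence
$H(w;X^\flat)-H(w;X)\le\delta+o_\P(1)$.

Given $\cF_J$, the vector $r$ is centered and independent of $(X,w)$. Therefore
$\|r-Q_Jr\|=O_\P(1)$ and $\hat r\cdot X\Pi_Jw=O_\P(1)$. It follows that
\[
\|X^\flat w-a-\tau r\|_n=o_\P(1),\qquad\tau={\rm w}(\cG)/\sqrt{\eta|I|}.
\]
On the event above, $\tau\ge2L$. The law of large numbers in $r$ then gives
\[
H(w;X^\flat)-H(w;X)=\frac\eta{2n}\sum_{i\in I}[u]_{n,i}\,(\tau-|a_i|)_++o_\P(1)
\ge\frac{c_0^2\vartheta^2}{16L}-o_\P(1).
\]
Thus $\vartheta^2\le16L\delta/c_0^2$.
\end{proof}

\subsection{Conditioning on the support vectors}

Write $\hat f=\hat f_{n,0}$, and let
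\[
A=\{i:y_i\hat f(x_i)=\kappa_nt_i\},\qquad\cR=\{(x,t,y):y\hat f(x)>\kappa_nt\}.
\]
Let $\pi$ be the probability that a fresh sample falls in $\cR$. Deleting the samples outside
$A$ changes neither $\kappa_n$ nor $\hat f$. Otherwise, a small step from $\hat f$ toward the
new solution would increase the margin on the full sample, or keep it and decrease the norm.
Adding samples that lie in $\cR$ also changes nothing. So, given $A$ and the samples in $A$,
the other samples are i.i.d.\ from the data distribution conditioned on $\cR$.

We also need the bound
\begin{equation}\label{eq:CG}
\pi\le(n-|A|)/n+o_\P(1),
\end{equation}
which follows from an argument of Campi and Garatti \cite{CG}. Let $\mu_j$ be the law of $\pi$
for a sample of size $j$, restricted to the event that all $j$ constraints are active. By the
last paragraph, for a sample of any size $N\ge j$ in the same dimension,
\[
\P(|A|=j,\ \pi\in\de r)=\binom Nj\,r^{N-j}\mu_j(\de r).
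\]
Compare $N=n$ with $N=n+\ell$, where $\ell=\lfloor\eta n\rfloor$. For
$(n-j)/n+2\eta\le r\le1$, the ratio of the two measures is at most
$((n+\ell-j)/(nr))^\ell\le(1-\eta)^\ell$. Summing over $j$ proves \eqref{eq:CG}.

\subsection{Uniform convergence on the remaining samples}

Choose deterministic $\eps_n\to0$ such that $\kappa(f_n)\ge\kappa_n-\eps_n$ with probability
tending to one. The class
\[
\cN=\{f\in\cB_d:\ y_if(x_i)\ge(\kappa_n-\eps_n)t_i\ \text{ for all }i\in A\}
\]
is determined by the samples in $A$. Fix $\pi_0>0$, and work on the event $\{\pi>\pi_0\}$. Let
$N=\lceil2n/\pi_0\rceil$, and define
\[
\mathfrak R=\E\sup_{f\in\cN}\Big|\sum_{i\le N}\epsilon_if(x_i')\Big|,
\]
where the expectation is over fresh $x_i'\sim\gamma_d$ and independent signs $\epsilon_i$. We
claim that $\mathfrak R=o_\P(n)$.

Let $\lambda^*$ attain \eqref{eq:dual}. For small $\eta>0$, choose $\lambda\in\cD$ with
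$\lambda\ge0$ and $\|\lambda-\lambda^*\|\le\eta^2$, and write $\lambda_n=[\lambda]_n$. By
Theorems~\ref{thm:main}$(a)$ and~\ref{thm:limit}$(a)$,
\begin{equation}\label{eq:gap}
\Phi_n(y\odot\lambda_n,0)-\kappa_n\<\lambda_n,t\>_n\le C\eta^2+o_\P(1).
\end{equation}
So the slacks $s_i=y_i\hat f(x_i)-\kappa_nt_i\ge0$ satisfy
$\<\lambda_n,s\>_n\le C\eta^2+o_\P(1)$. Recall that $t$ has no atoms and is independent of $x$.
By the conditioning above, the fraction of indices $i\notin A$ with $s_i\le\eta$ is at most
$o_\eta(1)+o_\P(1)$, where $o_\eta(1)$ vanishes with $\eta$. Splitting according to whether
$s_i\le\eta$, we get $n^{-1}\sum_{i\notin A}\lambda_{n,i}\le o_\eta(1)+o_\P(1)$.

Since $\|(\lambda-M)_+\|\le\|(\lambda^*-M)_+\|+\eta^2$, truncation at a large level $M$ gives
the same bound for $\|\lambda_n\one_{A^c}\|_n$. Together with \eqref{eq:gap}, this shows the
following. For each $\delta>0$ and all small enough $\eta$, with probability tending to one,
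\[
\<y\odot\lambda_n,f(X)\>_n\ge\Phi_n(y\odot\lambda_n,0)-\delta^2\qquad\text{for all }f\in\cN.
\]

Write $f\in\cN$ as a probability mixture of neurons $a\sigma(w\cdot x)$, with $a=\pm1$. By
Markov's inequality, all but mass $\delta$ of the mixture has $w\in\cG_a$, where
\[
\cG_a=\big\{w\in\S^{d-1}:\ a\<y\odot\lambda_n,\sigma(Xw)\>_n\ge\Phi_n(y\odot\lambda_n,0)-\delta\big\}.
\]
If $aY\lambda^*\le0$ almost surely, then $\cG_a$ is empty for small $\delta$ and $\eta$, because
$\kappa^*>0$. Otherwise Lemma~\ref{lem:width} gives ${\rm w}(\cG_a)\le C\sqrt{\delta n}$, with
$C$ independent of $\delta$ and of small $\eta$. The contraction inequality yields
$\mathfrak R\le C\sqrt N(\sqrt{\delta n}+1+\delta\sqrt d)$. Since $\delta$ is arbitrary, the
claim follows.

Now let $\ell_f(x,t,y)=\min\{1,((\kappa_n-\eps_n)t-yf(x))_+\}$, and condition on $A$ and the
samples in $A$. Symmetrization and contraction give
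\[
\E\sup_{f\in\cN}\sum_{i\notin A}\big(\E[\ell_f\mid\cR]-\ell_f(x_i,t_i,y_i)\big)
\le2\,\E\sup_{f\in\cN}\sum_{i\notin A}\epsilon_if(x_i)\le4\,\mathfrak R.
\]
For the last step, note that at least $n$ of $N$ fresh samples fall in $\cR$ with probability
at least $1/2$, and that discarding terms cannot increase a Rademacher average. If
$\kappa(f)\ge\kappa_n-\eps_n$, then $f\in\cN$ and $\ell_f$ vanishes on all training samples. By
\eqref{eq:CG}, we get $\E[\ell_{f_n}\one_\cR]=o_\P(1)$ on $\{\pi>\pi_0\}$, where the expectation
is over a fresh sample. Off this event, the expectation is at most $\pi_0$. Therefore
\begin{equation}\label{eq:fresh}
\E[\ell_{f_n}\one_\cR]\pto0.
\end{equation}

\subsection{Conclusion}

Let $\nu$ be the law of $(x,t)$ together with an independent uniform label. The data
distribution has density $2\,\P(y\mid x,t)$ with respect to $\nu$. By Assumption~\ref{as:2},
this density is positive, and its law does not depend on $n$. Hence \eqref{eq:fresh} also holds
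under $\nu$.

Fix $\eta\in(0,1)$ and $M$, and suppose that $(af_n(x))_++\eta<a\hat f(x)\le M$. If $y=a$ and
$\kappa^*t\in[a\hat f(x)-2\eta/3,\ a\hat f(x)-\eta/3]$, then $\ell_{f_n}\one_\cR\ge\eta/4$ for
large $n$. This interval lies in $[\eta/3,M]$, and $t$ has full support. So the conditional
$\nu$-probability of the event is at least some $c(\eta,M)>0$. By \eqref{eq:fresh}, the set of
such $x$ has $\gamma_d$-measure $o_\P(1)$. Finally $\gamma_d\{|\hat f|>M\}\le M^{-2}$, and we let
$M\to\infty$.\qed

\begin{thebibliography}{WHL+25}\small
\bibitem[AC15]{AC} A.~Auffinger and W.-K.~Chen, \emph{On properties of Parisi measures},
Probab. Theory Related Fields 161 (2015).
\bibitem[ASS03]{ASS} M.~Aizenman, R.~Sims, and S.~Starr, \emph{Extended variational principle
for the Sherrington--Kirkpatrick spin-glass model}, Phys. Rev. B 68 (2003).
\bibitem[Bac17]{Bach} F.~Bach, \emph{Breaking the curse of dimensionality with convex neural
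networks}, J. Mach. Learn. Res. 18 (2017).
\bibitem[BELM20]{BELM} S.~Bubeck, R.~Eldan, Y.~T.~Lee, and D.~Mikulincer, \emph{Network size and
weights size for memorization with two-layers neural networks}, NeurIPS, 2020.
\bibitem[BES+22]{Ba} J.~Ba, M.~Erdogdu, T.~Suzuki, Z.~Wang, D.~Wu, and G.~Yang,
\emph{High-dimensional asymptotics of feature learning: How one gradient step improves the
representation}, NeurIPS, 2022.
\bibitem[Bol14]{Bolt} E.~Bolthausen, \emph{An iterative construction of solutions of the TAP
equations for the Sherrington--Kirkpatrick model}, Comm. Math. Phys. 325 (2014).
\bibitem[CB20]{CB} L.~Chizat and F.~Bach, \emph{Implicit bias of gradient descent for wide
two-layer neural networks trained with the logistic loss}, COLT, 2020.
\bibitem[CG23]{CG} M.~Campi and S.~Garatti, \emph{Compression, generalization and learning},
J. Mach. Learn. Res. 24 (2023).
\bibitem[CM26]{CM} H.-B.~Chen and J.-C.~Mourrat, \emph{On Hamilton--Jacobi equations and
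perceptron models}, arXiv:2611.20870.
\bibitem[CPS23]{CPS} W.-K.~Chen, D.~Panchenko, and E.~Subag, \emph{Generalized TAP free energy},
Comm. Pure Appl. Math. 76 (2023).
\bibitem[ETZK25]{ETZK} V.~Erba, E.~Troiani, L.~Zdeborov\'a, and F.~Krzakala, \emph{The nuclear
route: Sharp asymptotics of ERM in overparameterized quadratic networks}, 2025.
\bibitem[FP16]{FP} S.~Franz and G.~Parisi, \emph{The simplest model of jamming}, J. Phys. A 49
(2016).
\bibitem[Gar88]{Gardner} E.~Gardner, \emph{The space of interactions in neural network models},
J. Phys. A 21 (1988).
\bibitem[JT16]{JT} A.~Jagannath and I.~Tobasco, \emph{A dynamic programming approach to the
Parisi functional}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem[KS03]{KS} K.~Kuwae and T.~Shioya, \emph{Convergence of spectral structures: a functional
analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. 11 (2003).
\bibitem[LS22]{LS} T.~Liang and P.~Sur, \emph{A precise high-dimensional asymptotic theory for
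boosting and minimum-$\ell_1$-norm interpolated classifiers}, Ann. Statist. 50 (2022).
\bibitem[Mou21]{Mourrat} J.-C.~Mourrat, \emph{Nonconvex interactions in mean-field spin glass
models}, Probab. Math. Phys. 2 (2021).
\bibitem[MRSS23]{MRSS} A.~Montanari, F.~Ruan, B.~Saeed, and Y.~Sohn, \emph{Universality of
max-margin classifiers}, arXiv:2310.00176.
\bibitem[MRSY19]{MRSY} A.~Montanari, F.~Ruan, Y.~Sohn, and J.~Yan, \emph{The generalization error
of max-margin linear classifiers: Benign overfitting and high dimensional asymptotics in the
overparametrized regime}, arXiv:1911.01544.
\bibitem[MU25]{MU} A.~Montanari and P.~Urbani, \emph{Dynamical decoupling of generalization and
overfitting in large two-layer networks}, 2025.
\bibitem[MZ24]{MZ24} A.~Montanari and K.~Zhou, \emph{Which exceptional low-dimensional
projections of a Gaussian point cloud can be found in polynomial time?}, arXiv:2406.02970.
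\bibitem[MZ26]{MZ26} A.~Montanari and K.~Zhou, \emph{Replica symmetry breaking and algorithmic
thresholds in empirical risk minimization under multi-index model}, arXiv:2606.28573.
\bibitem[Ope26]{OAI} OpenAI, \emph{The free energy of the spherical random perceptron}, preprint,
github.com/openai/math, September 2026.
\bibitem[Pan13]{Pan} D.~Panchenko, \emph{The Sherrington--Kirkpatrick model}, Springer, 2013.
\bibitem[Sub24]{Subag} E.~Subag, \emph{Free energy landscapes in spherical spin glasses}, Duke
Math. J. 173 (2024).
\bibitem[WHL+25]{WHLFM} G.~Wen, H.~Hu, Y.~M.~Lu, Z.~Fan, and T.~Misiakiewicz, \emph{When does
Gaussian equivalence fail and how to fix it: Non-universal behavior of random features with
quadratic scaling}, arXiv:2512.03325.
\bibitem[WLLM19]{WLLM} C.~Wei, J.~D.~Lee, Q.~Liu, and T.~Ma, \emph{Regularization matters:
Generalization and optimization of neural nets v.s.\ their induced kernel}, NeurIPS, 2019.
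\end{thebibliography}

\end{document}
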